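\documentclass[a4paper,10pt,leqno]{amsart}
\title{Periodic flats and the Tits alternative for $\CAT(0)$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\conv}{conv}
\newcommand{\CAT}{{\operatorname{CAT}}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\dd}{{\partial}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\x}{{\times}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem*{mtheorem*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
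\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem*{summary*}{Summary}
\makeatletter\let\c@equation=\c@theorem\makeatother
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let a group act by isometries on a proper $\CAT(0)$-space, and suppose that
it translates cocompactly along a flat that bounds no flat half-space. We
show that the group preserves a flat, fixes a point at infinity, or contains
a non-abelian free group. For flats of dimension one this is the classical
theorem on rank one isometries. It follows that a $\CAT(0)$-group is
virtually abelian or contains a non-abelian free group, provided that one
flat of maximal dimension is periodic.
\end{abstract}

\maketitle

\section*{Introduction}

Bartels and L\"uck~\cite{BL} associate to a $\CAT(0)$-space a flow space and
use it for the Farrell-Jones Conjecture. Two features separate their
situation from the hyperbolic one: the flow does not contract along flats,
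and the axes of an isometry come in parallel families. They get around the
first by means of a homotopy action on a large ball.

The same two features stand in the way of a basic open question about
$\CAT(0)$-groups, the \emph{Tits alternative}: is such a group, or more
generally any of its subgroups, either virtually abelian or large enough to
contain a non-abelian free group? A ping-pong argument needs actual
contraction. In this paper we produce such contraction from a single periodic
flat of arbitrary dimension. A flat is called \emph{Morse} if it bounds no
flat half-space, see Definition~\ref{def:morse}. Our main result is the
following.

\begin{mtheorem*}
Let $G$ act by isometries on a proper $\CAT(0)$-space $X$. Suppose that some
subgroup of $G$ preserves a Morse flat $F$ of positive dimension and acts on
it cocompactly by translations. Then at least one of the following holds:
\begin{enumerate}
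\item $G$ preserves a flat parallel to $F$;
\item $G$ fixes a point of $\dd F$;
\item $G$ contains a free group of rank two that embeds as a discrete
  subgroup of $\Isom(X)$.
\end{enumerate}
\end{mtheorem*}

The action need not be proper or cocompact. The space need not be
geodesically complete, and nothing is assumed about flats other than $F$.
For proper actions the conclusion becomes algebraic.

\begin{corollary}\label{cor:proper}
Let $G$ act properly by isometries on a proper $\CAT(0)$-space. Let
$A\subseteq G$ be a subgroup that acts cocompactly on a Morse flat of positive
dimension. Then $A$ has finite index in $G$ and $G$ is virtually abelian, or
$G$ contains a non-abelian free group.
\end{corollary}

\begin{corollary}\label{cor:closing}
Let $G$ act properly and cocompactly by isometries on a proper
$\CAT(0)$-space $X$, and let $r$ be the maximal dimension of a flat in $X$.
Then every subgroup of $G$ that contains $\IZ^r$ is virtually abelian or
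contains a non-abelian free group.
\end{corollary}

Gromov's Flat Closing Problem~\cite[6.B$_3$]{Gromov} asks whether $G$ always
contains $\IZ^r$. Thus a positive answer for $G$ settles the Tits alternative
for the group $G$ itself. Corollary~\ref{cor:anti-torus} gives a second
sufficient condition, which excludes the anti-tori of Wise~\cite{Wise}.

For $\dim F=1$ the hypothesis of the Main Theorem says that $G$ contains a
rank one isometry. This case goes back to Ballmann,
see~\cite[Chapter~III.3]{Ballmann} and~\cite{Hamenstaedt}. In higher rank the
known results use additional structure, namely linearity~\cite{Tits},
hyperplanes in cube complexes~\cite{SW,CS}, or two-dimensional
complexes~\cite{BB,OP}, or they deduce free subgroups from rank rigidity, as
Stadler does for spaces without $3$-flats~\cite{St3}. For general spaces,
Adams and Ballmann~\cite{AB} show that an amenable group preserves a flat or
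fixes a point at infinity. The work closest to ours is that of
Stadler~\cite{St1,St2}. He proves rank rigidity for geometric actions with a
periodic Morse $k$-flat, under the further hypothesis that every geodesic lies
in a $k$-flat. We make no such hypothesis, and we do not obtain rigidity.

Our result falls short of the Tits alternative for all $\CAT(0)$-groups. We do
not know whether every proper cocompact action has a periodic Morse flat, and
we say nothing about subgroups without one. Remark~\ref{rem:periodicity}
points out the step in which periodicity is essential to the argument.

In Section~\ref{sec:parallel} we study the parallel sets of the subflats of
$F$ and show that there are only countably many of them. The projection
argument used there is a variant of the one by which Stadler~\cite{St1} shows
that half-planes attached to a flat are mutually orthogonal. We also attach to
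every point of $\dd X$ a convex body in $F$.

Section~\ref{sec:translations} contains the main new step,
Proposition~\ref{prop:nearer}. A closed invariant set $M\subseteq\dd X$ has a
point $m\in M\cap\dd F$ such that no other point of $M$ close to $m$ has $m$
as a nearest point in $M\cap\dd F$, where distances are measured in the angular
metric.

In Section~\ref{sec:proximal} we choose $M$ minimal and proximal. Here we
follow Guralnik and Swenson~\cite{GS}, who introduced limits of group elements
along ultrafilters, pulling from a boundary point, and incompressible sets
into the study of $\CAT(0)$-boundaries. Proximality allows us to shrink finite
subsets of $M$. The difficulty is to shrink balls in the angular metric, since
they need not be compact in that metric. This is done in
Section~\ref{sec:contraction}, by combining Proposition~\ref{prop:nearer} with
the $\pi$-convergence of Papasoglu and Swenson~\cite{PS}.

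In Section~\ref{sec:ping-pong} we play ping-pong and prove the Main Theorem.
As in~\cite{Tits}, we need products that can be controlled together with their
inverses. Properness of the action enters only in Section~\ref{sec:proper},
where the corollaries are proved.

\subsection*{Conventions}
Throughout, $X$ is a proper $\CAT(0)$-space and $\overline{X}=X\cup\dd X$
carries the cone topology, in which it is compact and metrizable. Topological
terms refer to this topology. The \emph{angular metric} on $\dd X$ is
$\angle(\xi,\eta):=\sup_{x\in X}\angle_x(\xi,\eta)$. We write
\emph{$\angle$-compact}, \emph{$\angle$-dense} and so on when we mean the
topology of this metric. We use the following standard facts,
see~\cite[Chapters~II.3, II.8 and~II.9]{BH}.
\begin{itemize}
\item For fixed $x$ the function $\angle_x$ is continuous on
  $(\overline{X}-\{x\})^2$. Hence $\angle$ is lower semicontinuous on
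  $\dd X\x\dd X$. The metric $\angle$ is complete, and its topology is at least
  as fine as the cone topology.
\item For $x\neq y\in X$ and $\zeta\in\dd X$ we have
  $\angle_x(y,\zeta)+\angle_y(x,\zeta)\le\pi$. In case of equality the segment
  $[x,y]$ and the two rays to $\zeta$ bound a flat half-strip.
\item The Busemann function $b_\zeta$ is convex and $1$-Lipschitz. Up to
  additive constants it depends continuously on $\zeta$, for the topology of
  uniform convergence on compact sets. If $c$ is a ray with endpoint $\xi$,
  then the right derivative of $b_\zeta\circ c$ at $t$ is
  $-\cos\angle_{c(t)}(\zeta,\xi)$, and it tends to $-\cos\angle(\zeta,\xi)$ as
  $t\to\infty$.
\end{itemize}

\subsection*{Parallel sets and Morse flats}
A \emph{flat} is a subspace isometric to some $\IR^k$. Two flats are
\emph{parallel} if their Hausdorff distance is finite. The \emph{parallel set}
$P(F)$ of a flat $F$ is the union of all flats parallel to $F$. It is closed
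and convex and splits canonically as $F\x C$. For lines this
is~\cite[II.2.14]{BH}, and the general case follows by iteration. The parallel
set of a point is $X$.

\begin{definition}[Morse flat]\label{def:morse}
A $k$-dimensional flat $F$ is \emph{Morse} if it is not the boundary of a
subspace isometric to $\IR^k\x[0,\infty)$. Equivalently, the factor $C$ of
$P(F)$ is bounded, or $\dd P(F)=\dd F$.
\end{definition}

The term is taken from~\cite{St2}, where it refers to the Morse quasiflats
of~\cite{HKS}.


\section{Parallel sets and Busemann functions along a flat}
\label{sec:parallel}

\begin{summary*}
No group acts in this section. We show that the parallel sets of the lines in
a flat come from a countable family of subflats (see
Proposition~\ref{prop:countable}). We then record the asymptotic slopes of a
Busemann function along the flat by a convex body (see
Notation~\ref{not:K}).
\end{summary*}

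\begin{convention}\label{conv:flat}
Let $F\subseteq X$ be a flat of dimension $k\ge1$. We identify $F$ with
$\IR^k$, write $o$ for the origin, and identify $\dd F$ with the unit sphere
$S\subseteq\IR^k$.
\end{convention}

On $S$ the angular metric is the round metric. In particular $S$ is
$\angle$-compact, and the two topologies agree on it.

\subsection{Parallel sets of subflats}

\begin{lemma}\label{lem:intersection}
Let $V,W\subseteq F$ be linear subspaces. Then $P(V)\cap P(W)=P(V+W)$, and the
nearest point projection onto $P(W)$ maps $P(V)$ into $P(V+W)$.
\end{lemma}

\begin{proof}
Let $y\in P(V)$ and let $V'$ be the flat through $y$ parallel to $V$. Since
$V\subseteq F\subseteq P(W)$, the convex function $d(-,P(W))$ is bounded on
$V'$ and hence constant. By~\cite[II.2.12]{BH} the projection of $V'$ to
$P(W)$ is a flat parallel to $V'$. So $y$ is projected into $P(V)\cap P(W)$.

Suppose that $y$ also lies in $P(W)=W\x C$. Then $V'\subseteq P(W)$. The images
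of $V$ and $V'$ in $C$ are parallel flats. The product of $W$ with the image
of $V'$ is therefore a flat through $y$ parallel to $V+W$. This proves
$P(V)\cap P(W)\subseteq P(V+W)$. The other inclusion is clear.
\end{proof}

\begin{proposition}\label{prop:countable}
There is a countable set $\calv$ of linear subspaces of $F$ such that for
every $s\in S$ there is $V\in\calv$ with $s\in V$ and $P(\IR s)=P(V)$.
\end{proposition}

\begin{proof}
For $y\in X$ put $V_y:=\{v\in F\mid y\in P(\IR v)\}$. By
Lemma~\ref{lem:intersection} this is a linear subspace, and $y\in P(V_y)$. We
claim that only countably many subspaces arise in this way.

Fix $j<k$. Let $Y_j$ be the union of the sets $P(W)$ over all linear subspaces
$W\subseteq F$ of dimension $j+1$. It is closed, by compactness of the
Grassmannian and the Arzel\`a-Ascoli theorem. For each $j$-dimensional subspace
$V$ of the form $V_y$ choose one such point $y=y_V$. Then $y_V\notin Y_j$, so
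$\e_V:=d(y_V,Y_j)>0$. Let $W\neq V$ be a second such subspace. By
Lemma~\ref{lem:intersection} the point of $P(W)$ nearest to $y_V$ lies in
$P(V+W)\subseteq Y_j$. Hence $d(y_V,y_W)\ge\e_V$, and by symmetry
$d(y_V,y_W)\ge\e_W$. So the open balls of radius $\e_V/2$ around the points
$y_V$ are disjoint. Since $X$ is separable, the claim follows.

Let $\calv$ consist of the finite intersections of the subspaces $V_y$. Given
$s\in S$, let $V$ be the intersection of all $V_y$ with $y\in P(\IR s)$.
Finitely many of them suffice, so $V\in\calv$. We have $s\in V$ and
$P(\IR s)\subseteq P(V)\subseteq P(\IR s)$.
\end{proof}

We call $s\in S$ \emph{regular} if $P(\IR s)=P(F)$. If $s$ is regular, so is
$-s$. By Proposition~\ref{prop:countable} almost every $s\in S$ is regular.

\subsection{The convex body of a boundary point}

\begin{notation}\label{not:K}
For $\zeta\in\dd X$ let $\beta_\zeta\colon F\to\IR$ be the restriction of
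$b_\zeta$, normalized by $\beta_\zeta(o)=0$. Put
\[
 \sigma_\zeta(v):=\lim_{t\to\infty}\frac{\beta_\zeta(tv)}{t},\qquad
 K_\zeta:=\{p\in F\mid\langle p,v\rangle\le\sigma_\zeta(v)
   \text{ for all }v\in F\}.
\]
\end{notation}

The function $\sigma_\zeta$ is convex and positively homogeneous, and
\begin{equation}\label{eq:slope}
 \sigma_\zeta(s)=-\cos\angle(\zeta,s)\qquad\text{for }s\in S.
\end{equation}
It is the support function of $K_\zeta$, which is a non-empty compact convex
subset of the closed unit ball. Every subgradient of $\beta_\zeta$ lies in
$K_\zeta$. The subgradients of $\sigma_\zeta$ at $s$ are the points
$p\in K_\zeta$ with $\langle p,s\rangle=\sigma_\zeta(s)$. For $c\in S$ we have
$\beta_c=-\langle c,-\rangle$ and $K_c=\{-c\}$.

\begin{lemma}\label{lem:affine}
Let $\zeta\in\dd X$.
\begin{enumerate}
\item\label{lem:affine:line} If $\beta_\zeta$ is affine on a line $z+\IR s$,
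  then $\zeta\in\dd P(\IR s)$.
\item\label{lem:affine:proj} If $\zeta\in\dd P(V)$ for a linear subspace
  $V\subseteq F$, then all points of $K_\zeta$ have the same orthogonal
  projection to $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{lem:affine:line}
There is $\theta$ such that at every point of the line the ray to $\zeta$
makes the angle $\theta$ with $s$ and the angle $\pi-\theta$ with $-s$. If
$\theta\in\{0,\pi\}$, then $\zeta=\pm s$. Otherwise let $\rho_t$ be the ray
from $z+ts$ to $\zeta$. Any two of these rays bound a flat half-strip. So
$t\mapsto\rho_t(\tau)$ is a line parallel to $\IR s$ for each $\tau\geq 0$, and
$\rho_0$ lies in $P(\IR s)$.

\eqref{lem:affine:proj}
On $P(V)=V\x C$ the function $b_\zeta$ is the sum of a linear function $\ell$
on $V$ and a function on $C$. Hence $\sigma_\zeta(\pm v)=\pm\ell(v)$ for
$v\in V$, and $\langle p,v\rangle=\ell(v)$ for all $p\in K_\zeta$.
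\end{proof}


\section{Dynamics of the translation group}
\label{sec:translations}

\begin{summary*}
We determine how translations along a Morse flat act on $\dd X$. In a regular
direction they push every point into $S$ (see Lemma~\ref{lem:pull}). Other
sequences of translations retain any prescribed subgradient of $\sigma_\zeta$
(see Lemma~\ref{lem:face}). Together with Proposition~\ref{prop:countable}
this yields Proposition~\ref{prop:nearer}.
\end{summary*}

\begin{convention}\label{conv:periodic}
In addition to Convention~\ref{conv:flat}, let
\begin{itemize}
\item the flat $F$ be Morse;
\item $A$ be a group that acts by isometries on $X$, preserves $F$, and acts
  on $F$ cocompactly by translations.
\end{itemize}
\end{convention}

The group $A$ fixes $S$ pointwise. So~\eqref{eq:slope} and the lower
semicontinuity of $\angle$ give
\begin{equation}\label{eq:monotone}
 \sigma_{\zeta'}\le\sigma_\zeta\quad\text{and}\quad
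 K_{\zeta'}\subseteq K_\zeta
 \qquad\text{for all }\zeta'\in\overline{A\zeta}.
\end{equation}

\subsection{Limits under translations}

A sequence $(a_n)$ in $A$ \emph{pulls from} $s\in S$ if the sequence of points
$a_n(ns)$ is bounded. Such sequences exist for every $s$. If $(a_n)$ pulls from
$s$, then $(a_n^{-1})$ pulls from $-s$. Moreover $a_nx\to-s$ and
$a_n^{-1}x\to s$ for all $x\in X$.

\begin{lemma}\label{lem:pull}
Let $(a_n)$ pull from a regular point $s\in S$, and let $\zeta\in\dd X$. Then
every accumulation point $c$ of $(a_n\zeta)$ lies in $S$. It satisfies
$\angle(c,s)=\angle(\zeta,s)$ and $-c\in K_\zeta$.
\end{lemma}

\begin{proof}
Pass to a subsequence with $a_n\zeta\to c$ and $a_n(ns)\to z\in F$. For
$t\in\IR$ we get
\[
 \beta_c(z+ts)-\beta_c(z)
 =\lim_{n\to\infty}\bigl(\beta_\zeta((n+t)s)-\beta_\zeta(ns)\bigr)
 =t\,\sigma_\zeta(s).
\]
Thus $\sigma_c(s)=\sigma_\zeta(s)$. By
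Lemma~\ref{lem:affine}~\eqref{lem:affine:line} the point $c$ lies in
$\dd P(\IR s)=\dd P(F)=S$. The last assertion follows
from~\eqref{eq:monotone}.
\end{proof}

\begin{corollary}\label{cor:hull}
Let $M\subseteq\dd X$ be non-empty, closed and $A$-invariant. Put
$E:=M\cap S$. Then for every $\zeta\in M$ the set $K_\zeta$ meets $-E$ and is
contained in the convex hull $\conv(-E)$.
\end{corollary}

\begin{proof}
For every regular $s$, Lemma~\ref{lem:pull} provides $c\in E$ with
$-c\in K_\zeta$ and $\sigma_\zeta(s)=\langle-c,s\rangle$. Regular points are
dense in $S$. So $\sigma_\zeta$ is bounded above by the support function of
$\conv(-E)$.
\end{proof}

\begin{lemma}\label{lem:face}
Let $\zeta\in\dd X$ and $s\in S$, and let $p$ be a subgradient of
$\sigma_\zeta$ at $s$. Then there is
$\zeta'\in\overline{A\zeta}\cap\dd P(\IR s)$ with $p\in K_{\zeta'}$.
\end{lemma}

\begin{proof}
Since $p\in K_\zeta$, the convex function
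$\psi:=\beta_\zeta-\langle p,-\rangle$ has non-negative asymptotic slope in
every direction. Therefore $z\mapsto\psi(z)+|z|/n$ attains its minimum at some
$z_n\in F$, and
\[
 \psi(z)\ge\psi(z_n)-|z-z_n|/n\qquad\text{for all }z\in F.
\]
Choose $a_n\in A$ such that the sequence $(a_nz_n)$ is bounded. After passing
to a subsequence, $a_nz_n\to z'$ and $a_n\zeta\to\zeta_1$. The elements $a_n$
act on $F$ by translations, so they change $\langle p,-\rangle$ only by
constants. It follows that $\psi_1:=\beta_{\zeta_1}-\langle p,-\rangle$ attains
its minimum at $z'$. By~\eqref{eq:monotone} the asymptotic slope of $\psi_1$
in the direction $s$ is at most $\sigma_\zeta(s)-\langle p,s\rangle=0$. Hence
$\psi_1$ attains its minimum at every point of the ray $z'+[0,\infty)s$.

Now let $(a_n')$ pull from $s$. After passing to a subsequence,
$a_n'(z'+ns)\to z''$ and $a_n'\zeta_1\to\zeta'$. Then
$\beta_{\zeta'}-\langle p,-\rangle$ attains its minimum at every point of the
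line $z''+\IR s$. So $p$ is a subgradient of $\beta_{\zeta'}$, and
$\beta_{\zeta'}$ is affine on this line. We conclude $p\in K_{\zeta'}$, and
$\zeta'\in\dd P(\IR s)$ by Lemma~\ref{lem:affine}~\eqref{lem:affine:line}.
\end{proof}

\subsection{Generic points of an invariant set}

\begin{proposition}\label{prop:nearer}
Let $M\subseteq\dd X$ be non-empty, closed and $A$-invariant, and put
$E:=M\cap S$. Then there are $m\in E$ and $\delta_0>0$ with the following
property: for every $\zeta\in M$ with $0<\angle(\zeta,m)<\delta_0$ there is
$m'\in E$ such that
\[
 \angle(\zeta,m')<\angle(\zeta,m).
\]
\end{proposition}

\begin{proof}
The set $E$ is compact, and it is non-empty by Corollary~\ref{cor:hull}. Let
$\calv$ be as in Proposition~\ref{prop:countable}. For $V\in\calv$ the boundary
of $E\cap V$ in $E$ is nowhere dense in $E$. By Baire's theorem there is
$m\in E$ that lies in none of these boundaries. Pick $V\in\calv$ with $m\in V$
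and $P(\IR m)=P(V)$. Then $V$ contains a neighborhood of $m$ in $E$.

Call a unit vector $w$ \emph{tangent} if it is a limit of vectors
$(m_j-m)/|m_j-m|$ with $m_j\in E-\{m\}$ and $m_j\to m$. Tangent vectors are
orthogonal to $m$. We choose $\delta_0\in(0,\pi/2)$ such that for every
$c\in E$ with $0<\angle(c,m)<\delta_0$
\begin{itemize}
\item $c$ lies in $V$;
\item there is a tangent vector $w$ with $\langle c,w\rangle>0$.
\end{itemize}
To see that the second condition can be arranged, suppose that it fails for a
sequence $c_j\to m$. Along a subsequence $(c_j-m)/|c_j-m|$ converges to a
tangent vector $w$. Then $\langle c_j,w\rangle=\langle c_j-m,w\rangle>0$ for
large $j$ in this subsequence, a contradiction.

Let $\zeta\in M$ with $\delta:=\angle(\zeta,m)\in(0,\delta_0)$. Let $p$ be any
subgradient of $\sigma_\zeta$ at $m$, so that
$\langle p,m\rangle=-\cos\delta$. Lemma~\ref{lem:face} provides
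$\zeta'\in M\cap\dd P(V)$ with $p\in K_{\zeta'}$. By Corollary~\ref{cor:hull}
there is $c\in E$ with $-c\in K_{\zeta'}$. By
Lemma~\ref{lem:affine}~\eqref{lem:affine:proj} the vectors $p$ and $-c$ have
the same projection to $V$. Since $m\in V$, this gives $\angle(c,m)=\delta$.
Hence $c\in V$. So the projection of $p$ to $V$ is the unit vector $-c$.
Because $|p|\le1$, we obtain $p=-c$.

We have shown that every subgradient of $\sigma_\zeta$ at $m$ is a unit
vector. The subgradients form a convex set, so there is only one. Thus
$\sigma_\zeta$ is differentiable at $m$, with gradient $-c$ for some $c\in E$
with $\angle(c,m)=\delta$. Choose a tangent vector $w$ with
$\langle c,w\rangle>0$ and a sequence $m_j\to m$ in $E$ that defines it. Then
\[
 \lim_{j\to\infty}\frac{\sigma_\zeta(m_j)-\sigma_\zeta(m)}{|m_j-m|}
 =-\langle c,w\rangle<0 .
\]
By~\eqref{eq:slope} we can take $m':=m_j$ for large $j$.
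\end{proof}

\begin{remark}\label{rem:periodicity}
In the proof of Lemma~\ref{lem:face} we have no control over the points $z_n$.
They may drift away from the ray $[0,\infty)s$. Periodicity allows us to move
them back without leaving $F$. If one knew only that the isometry group of $X$
is cocompact, the limit would be taken along another flat depending on $\zeta$
and $s$, and Proposition~\ref{prop:countable} would no longer provide one
countable family that serves all $\zeta$ and $s$.
\end{remark}


\section{A proximal minimal set}
\label{sec:proximal}

\begin{summary*}
Unless $G$ preserves a flat or fixes a point of $S$, we find a minimal set
$M\subseteq\dd X$ without isolated points that can be collapsed, in the sense
of pointwise convergence, to any one of its points (see
Proposition~\ref{prop:proximal}).
\end{summary*}

\begin{convention}\label{conv:G}
In addition to Convention~\ref{conv:periodic}, let $G$ be a group that contains
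$A$ and acts by isometries on $X$, extending the action of $A$.
\end{convention}

Let $\cale$ be the \emph{Ellis semigroup} of the action on $\dd X$, that is,
the closure of the image of $G$ in the space of all maps $\dd X\to\dd X$ with
the topology of pointwise convergence. It is compact and closed under
composition, and $\cale\xi=\overline{G\xi}$ for $\xi\in\dd X$. By lower
semicontinuity every element of $\cale$ is $1$-Lipschitz for $\angle$. We need
the following part of the structure theory, see~\cite[Chapter~6]{Auslander}.
The semigroup $\cale$ has a minimal left ideal $I$. For every element of $I$
there is an idempotent $u\in I$ such that the element lies in $u\cale u$, and
$u\cale u$ is a group with identity $u$.

\begin{proposition}\label{prop:proximal}
Suppose that $G$ preserves no flat parallel to $F$ and fixes no point of $S$.
Then there is a non-empty closed $G$-invariant set $M\subseteq\dd X$ without
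isolated points such that for every $m\in M$ some $v\in\cale$ satisfies
$v(M)=\{m\}$. In particular every orbit in $M$ is dense in $M$.
\end{proposition}

\begin{proof}
For regular $s\in S$ let $t_s\in\cale$ be a cluster point of a sequence that
pulls from $s$. By Lemma~\ref{lem:pull},
\begin{equation}\label{eq:t}
 t_s(\dd X)\subseteq S\qquad\text{and}\qquad
 \angle(t_s\zeta,s)=\angle(\zeta,s)\quad\text{for all }\zeta\in\dd X.
\end{equation}
Fix one regular $s_0$, a minimal left ideal $I$ and $w\in I$. Then
$t_{s_0}w\in I$ lies in a group $\Gamma=u\cale u$ as above. Since $u$ is the
product of $t_{s_0}w$ and its inverse, $Q:=u(\dd X)$ is contained in $S$. The
set $Q$ is the fixed set of the $1$-Lipschitz map $u$. So it is closed, and it
contains the arc of $S$ between any two of its points that are not antipodal.
Thus $\widehat Q:=[0,\infty)\cdot Q$ is a closed convex cone in $F$. The group
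$\Gamma$ acts on $Q$ by $1$-Lipschitz maps, hence by isometries.

We claim that $\widehat Q$ is not a linear subspace. Suppose that it is. Let
$g\in G$ and $\xi\in Q$, so that also $-\xi\in Q$. Let $s$ be regular. The map
$ut_sg^{-1}u\in\Gamma$ is isometric on $Q$, and $u$ is $1$-Lipschitz. Therefore
$t_sg^{-1}\xi$ and $t_sg^{-1}(-\xi)$ are antipodal points of $S$.
From~\eqref{eq:t} we get
\[
 \angle(\xi,gs)+\angle(-\xi,gs)
 =\angle(g^{-1}\xi,s)+\angle(g^{-1}(-\xi),s)=\pi .
\]
By continuity this holds for all $s\in S$. Now fix $s\in S$ and take
$\xi:=u(gs)$. Then $\angle(-\xi,gs)\ge\angle(u(-\xi),u(gs))=\pi$, and hence
$gs=\xi\in S$. So $G$ preserves $S$. Consequently it preserves $P(F)=F\x C$
and its splitting. It fixes the circumcenter of the bounded space $C$ and thus
preserves a flat parallel to $F$. This contradiction proves the claim.

The isometries of $Q$ extend to linear isometries of the span of $\widehat Q$.
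Consider the intersection of $\widehat Q$ with the unit ball and its centroid,
taken with respect to Lebesgue measure on this span. The centroid lies in
$\widehat Q$, and it is non-zero by the claim. Its direction $z\in Q$ is fixed
by $\Gamma$. Put $M:=\overline{Gz}=\cale z$. Then
\[
 u(M)=u\cale z=u\cale uz=\{z\}.
\]
If $m=w'z\in M$ with $w'\in\cale$, then $v:=w'u$ satisfies $v(M)=\{m\}$. In
particular all orbits in $M$ are dense.

If $M$ had an isolated point, then all its points would be isolated and $M$
would be finite. Then $u$ would act on $M$ as a permutation, and $M=\{z\}$.
This is impossible, because $G$ does not fix $z\in S$.
\end{proof}


\section{Contraction of angular balls}
\label{sec:contraction}

\begin{summary*}
We show that there is $\delta>0$ such that the angular $\delta$-neighborhood of
any $\angle$-compact subset of $M$ can be moved into any non-empty open subset
of $M$ (see Theorem~\ref{thm:contraction}). To this end we find a point
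$\alpha$ that is antipodal to all of $M\cap S$. Proposition~\ref{prop:nearer}
then implies that a sequence in $G$ that repels from $\alpha$ strictly
decreases the radius of a small ball.
\end{summary*}

\begin{convention}\label{conv:M}
In addition to Convention~\ref{conv:G}, let
\begin{itemize}
\item $M$ be as in Proposition~\ref{prop:proximal}, and $E:=M\cap S$;
\item $m\in E$ and $\delta_0$ be as in Proposition~\ref{prop:nearer};
\item $\delta\in(0,\delta_0)$ be a fixed number.
\end{itemize}
\end{convention}

\begin{notation}\label{not:N}
For a non-empty $\angle$-compact set $Z\subseteq M$ and $\rho\ge0$ put
\[
 N_\rho(Z):=\{\zeta\in M\mid\angle(\zeta,Z)\le\rho\}.
\]
This set is closed, by lower semicontinuity. For closed sets $Y,Y'\subseteq M$
we write $Y\rightsquigarrow Y'$ if for every neighborhood $U$ of $Y'$ in $M$
there is $g\in G$ with $gY\subseteq U$.
\end{notation}

The relation $\rightsquigarrow$ is transitive. We will often use the following
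consequence of compactness. If all accumulation points of all sequences
$(g_n\zeta_n)$ with $\zeta_n\in Y$ lie in $Y'$, then each neighborhood of $Y'$
contains $g_nY$ for all large $n$.

\subsection{Two convergence lemmas}

\begin{lemma}\label{lem:equicontinuity}
Let $Z\subseteq M$ be non-empty and $\angle$-compact, and let $D\subseteq Z$ be
countable and $\angle$-dense. Let $(g_n)$ be a sequence in $G$ such that
$g_n\eta$ converges to a point $\varphi(\eta)$ for each $\eta\in D$. Then the
$\angle$-closure $Z'$ of $\varphi(D)$ is $\angle$-compact. If
$\zeta_n\in N_\rho(Z)$, then all accumulation points of $(g_n\zeta_n)$ lie in
$N_\rho(Z')$.
\end{lemma}

\begin{proof}
The map $\varphi$ is $1$-Lipschitz and $\angle$ is complete, so $Z'$ is
$\angle$-compact. Choose $\eta_n\in Z$ with $\angle(\zeta_n,\eta_n)\le\rho$.
Suppose that $g_n\zeta_n\to\zeta'$ along a subsequence. We may assume that
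along this subsequence $\angle(\eta_n,\eta)\to0$ for some $\eta\in Z$. For
$\eta'\in D$ lower semicontinuity gives
$\angle(\zeta',\varphi(\eta'))\le\rho+\angle(\eta,\eta')$. Now let $\eta'$
tend to $\eta$.
\end{proof}

By a diagonal argument every sequence in $G$ has a subsequence to which this
lemma applies.

\begin{corollary}\label{cor:collapse}
If $Z\subseteq M$ is non-empty and $\angle$-compact and $\rho\geq 0$, then
$N_\rho(Z)\rightsquigarrow N_\rho(m)$.
\end{corollary}

\begin{proof}
Choose $v\in\cale$ with $v(M)=\{m\}$. There is a sequence in $G$ that converges
to $v$ at each point of a given countable set. Apply
Lemma~\ref{lem:equicontinuity}.
\end{proof}

The next lemma is the $\pi$-convergence of Papasoglu and Swenson~\cite{PS}. We
include the short proof, because our action need not be proper.

\begin{lemma}\label{lem:pi}
Let $g_n\in G$ and $\zeta_n\in\dd X$. Suppose that $g_no\to\xi^+\in\dd X$,
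$g_n^{-1}o\to\xi^-\in\dd X$, $\zeta_n\to\zeta$ and $g_n\zeta_n\to\zeta'$. Then
\[
 \angle(\zeta',\xi^+)\le\pi-\angle(\zeta,\xi^-).
\]
\end{lemma}

\begin{proof}
For $x,y\in X$ and large $n$ we have
\[
 \angle_x(g_ny,g_n\zeta_n)+\angle_y(g_n^{-1}x,\zeta_n)
 =\angle_x(g_ny,g_n\zeta_n)+\angle_{g_ny}(x,g_n\zeta_n)\le\pi .
\]
Let $n\to\infty$, and then take the supremum over $x$ and $y$.
\end{proof}

\subsection{A common antipode}

\begin{proposition}\label{prop:antipode}
There are $\alpha\in\dd X$ and a sequence $(g_j)$ in $G$ such that
\begin{enumerate}
\item\label{prop:antipode:angle} $\angle(\alpha,e)=\pi$ for all $e\in E$;
\item\label{prop:antipode:sequence} $g_jo\to m$ and $g_j^{-1}o\to\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Omega$ be the closure of the orbit $G(-m)$, and let $(a_n)$ pull from
$-m$. For $g\in G$ we have
\begin{equation}\label{eq:dual}
 a_ng^{-1}o\to m\qquad\text{and}\qquad (a_ng^{-1})^{-1}o\to g(-m).
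\end{equation}
By a diagonal argument, every $\alpha\in\Omega$ admits a sequence as
in~\eqref{prop:antipode:sequence}.

For $\e>0$ put $U_\e:=\{\xi\in\Omega\mid\angle(\xi,E)>\pi-\e\}$. This set is
open in $\Omega$, because $E$ is compact and $\angle$ is lower semicontinuous.
By Baire's theorem it suffices to show that each $U_\e$ is dense in $\Omega$.

Let $g\in G$ and let $W$ be an open neighborhood of $g(-m)$ in $\dd X$. Choose
$\eta\in(0,\e)$ such that $W$ contains the closed $\angle$-ball of radius
$\eta$ around $g(-m)$. Put $h_n:=a_ng^{-1}$. Pass to a subsequence for which
Lemma~\ref{lem:equicontinuity} applies to $E$, and let $E'\subseteq M$ be the
resulting $\angle$-compact set. The set
$\{\zeta\in M\mid\angle(\zeta,-m)>\pi-\eta\}$ is a neighborhood of $m$ in $M$.
By Corollary~\ref{cor:collapse} with $\rho=0$, some $h\in G$ moves
$E'\cup\{m\}$ into this neighborhood. So $\xi:=h^{-1}(-m)$ satisfies
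\[
 \angle(\xi,E')>\pi-\eta\qquad\text{and}\qquad\angle(\xi,m)>\pi-\eta .
\]
The first inequality, Lemma~\ref{lem:equicontinuity} and lower semicontinuity
give $\angle(h_n^{-1}\xi,E)=\angle(\xi,h_nE)>\pi-\eta$ for large $n$. So
$h_n^{-1}\xi\in U_\e$ for these $n$. Next apply Lemma~\ref{lem:pi} to the
sequence $(h_n^{-1})$, using~\eqref{eq:dual} and the second inequality. It
shows that all accumulation points of $(h_n^{-1}\xi)$ are within angle $\eta$
of $g(-m)$. Thus $h_n^{-1}\xi\in U_\e\cap W$ for large $n$.
\end{proof}

\subsection{Small sets}

\begin{definition}[Small set]\label{def:small}
A closed subset of $M$ is \emph{small} if it is contained in $N_\delta(Z)$ for
some non-empty $\angle$-compact $Z\subseteq M$.
\end{definition}

Points are small. Translates and finite unions of small sets are small.

\begin{theorem}\label{thm:contraction}
For every small set $Y$ and every non-empty open set $W\subseteq M$ there is
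$g\in G$ with $gY\subseteq W$.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:collapse} we have $Y\rightsquigarrow N_\delta(m)$, and
the orbit of $m$ meets $W$. So it suffices to prove
$N_\delta(m)\rightsquigarrow\{m\}$. Put
\[
 \rho:=\inf\{\rho'\ge0\mid N_\delta(m)\rightsquigarrow N_{\rho'}(m)\}
 \le\delta .
\]
By compactness, each open neighborhood of $N_\rho(m)$ contains $N_{\rho'}(m)$
for some $\rho'>\rho$. Hence $N_\delta(m)\rightsquigarrow N_\rho(m)$. We show
that $\rho=0$.

Suppose that $\rho>0$, and let $\zeta\in N_\rho(m)$. Then there is $e\in E$
with $\angle(\zeta,e)<\rho$. Indeed, if $\angle(\zeta,m)<\rho$ we take $e=m$,
and otherwise we use Proposition~\ref{prop:nearer}. Let $\alpha$ and $(g_j)$
be as in Proposition~\ref{prop:antipode}. Then
\[
 \angle(\zeta,\alpha)\ge\angle(e,\alpha)-\angle(\zeta,e)>\pi-\rho .
\]
The lower semicontinuous function $\angle(-,\alpha)$ attains its minimum on the
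compact set $N_\rho(m)$. So there is $\rho'\in[0,\rho)$ such that
$\angle(\zeta,\alpha)\ge\pi-\rho'$ for all $\zeta\in N_\rho(m)$. By
Lemma~\ref{lem:pi} all accumulation points of sequences $(g_j\zeta_j)$ with
$\zeta_j\in N_\rho(m)$ lie in $N_{\rho'}(m)$. Therefore
$N_\delta(m)\rightsquigarrow N_\rho(m)\rightsquigarrow N_{\rho'}(m)$, contrary
to the definition of $\rho$.
\end{proof}


\section{Free subgroups}
\label{sec:ping-pong}

\begin{summary*}
Theorem~\ref{thm:contraction} says nothing about the inverse of the element
$g$. We remedy this by inserting long translations along $F$, which we control
in both directions (see Proposition~\ref{prop:two-sided}). This allows us to
put four translates of a small set in general position and to prove the Main
Theorem.
\end{summary*}

We keep Convention~\ref{conv:M} and put $N:=N_\delta(E)$. This set is small.

\subsection{Translations and their inverses}

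\begin{proposition}\label{prop:two-sided}
There are a sequence $(a_n)$ in $A$ and non-empty open sets
$O_+,O_-\subseteq M$ such that the following holds for every neighborhood $U$
of $N$ in $M$:
\begin{enumerate}
\item\label{prop:two-sided:small} if $Y$ is small, then $a_nY\subseteq U$ and
  $a_n^{-1}Y\subseteq U$ for all large $n$;
\item\label{prop:two-sided:open} $a_nO_+\subseteq U$ and
  $a_n^{-1}O_-\subseteq U$ for all large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
The support function of $\conv(-E)$ is differentiable at almost every point of
$S$. So there is a regular $s\in S$ such that each of the two functions
$\langle-,\pm s\rangle$ has a unique maximum point on $\conv(-E)$. Let $(a_n)$
pull from $s$. Then $(a_n^{-1})$ pulls from $-s$. By symmetry it suffices to
prove the assertions about $a_n$.

\eqref{prop:two-sided:small}
Let $Y\subseteq N_\delta(Z)$ with $Z$ $\angle$-compact. Suppose that
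$\zeta_n\in Y$ and $a_n\zeta_n\to\zeta'$ along a subsequence. Pass to a further
subsequence to which Lemma~\ref{lem:equicontinuity} applies. By
Lemma~\ref{lem:pull} the set $Z'$ is contained in $E$. Hence $\zeta'\in N$.

\eqref{prop:two-sided:open}
The maximum point of $\langle-,s\rangle$ on $\conv(-E)$ is of the form $-c$
with $c\in E$. Since it is unique, there is $\e>0$ such that
\begin{equation}\label{eq:cap}
 p\in\conv(-E),\quad\langle p,s\rangle\ge-\langle c,s\rangle-\e
 \qquad\Longrightarrow\qquad\langle p,c\rangle\le-\cos\delta .
\end{equation}
Put $O_+:=\{\zeta\in M\mid\beta_\zeta(s)>-\langle c,s\rangle-\e\}$. This set
is open in $M$ and contains $c$.

Suppose that $\zeta_n\in O_+$ and $a_n\zeta_n\to\zeta'$ along a subsequence.
Fix $t>0$ and put $z_n:=a_n^{-1}(tc)$. The numbers $|z_n-ns|$ are bounded by
some $R$. Let $p_n$ be a subgradient of $\beta_{\zeta_n}$ at $z_n$. It lies in
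$\conv(-E)$ by Corollary~\ref{cor:hull}. The function $\beta_{\zeta_n}$ is
convex, $1$-Lipschitz and zero at $o$. Therefore
\[
 n\langle p_n,s\rangle+R\ \ge\ \langle p_n,z_n\rangle
 \ \ge\ \beta_{\zeta_n}(z_n)\ \ge\ \beta_{\zeta_n}(ns)-R
 \ \ge\ n\beta_{\zeta_n}(s)-R .
\]
So a limit $p$ of the $p_n$ along a further subsequence satisfies the
hypothesis of~\eqref{eq:cap}. Now $p_n$ is also a subgradient of
$\beta_{a_n\zeta_n}$ at $tc$. Hence $p$ is a subgradient of $\beta_{\zeta'}$ at
$tc$, and
\[
 \beta_{\zeta'}(tc)\le\langle p,tc\rangle\le-t\cos\delta .
\]
Since $t$ was arbitrary, \eqref{eq:slope} yields $\angle(\zeta',c)\le\delta$.
Thus $\zeta'\in N$.
\end{proof}

\begin{corollary}\label{cor:position}
Let $Y,Y'$ be small and let $W,W'\subseteq M$ be non-empty and open. Then there
is $g\in G$ with $gY\subseteq W$ and $g^{-1}Y'\subseteq W'$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:contraction} there are $h,h'\in G$ with $hN\subseteq W$ and
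$h'N\subseteq W'$. Then $U:=h^{-1}W\cap h'^{-1}W'$ is a neighborhood of $N$.
By Proposition~\ref{prop:two-sided}~\eqref{prop:two-sided:small} there is $n$
with $a_nh'^{-1}Y\subseteq U$ and $a_n^{-1}h^{-1}Y'\subseteq U$. Put
$g:=ha_nh'^{-1}$.
\end{proof}

\subsection{Ping-pong}

\begin{proof}[Proof of the Main Theorem]
Suppose that $G$ preserves no flat parallel to $F$ and fixes no point of
$\dd F$. Then Proposition~\ref{prop:proximal} applies, and we are in the
situation of Convention~\ref{conv:M}. Let $(a_n)$ and $O_\pm$ be as in
Proposition~\ref{prop:two-sided}. Put $O_1=O_3:=O_-$ and $O_2=O_4:=O_+$.

We construct by induction $g_1,\dots,g_4\in G$ and non-empty open sets
$W_0:=M,W_1,\dots,W_4\subseteq M$ such that for each $j$
\begin{itemize}
\item the sets $g_1N,\dots,g_jN$ and $W_j$ are pairwise disjoint;
\item $g_lN\subseteq g_iO_i$ for all $i,l\le j$ with $i\neq l$;
\item $W_j\subseteq g_iO_i$ for all $i\le j$.
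\end{itemize}
Given the data for $j-1$, pick $q\in W_{j-1}$. The open set $W_{j-1}-\{q\}$ is
non-empty, because $M$ has no isolated points. By Corollary~\ref{cor:position}
there is $g_j\in G$ with
\[
 g_jN\subseteq W_{j-1}-\{q\}\qquad\text{and}\qquad
 g_j^{-1}\Bigl(\{q\}\cup\bigcup_{i<j}g_iN\Bigr)\subseteq O_j .
\]
Put $W_j:=(W_{j-1}\cap g_jO_j)-g_jN$. This set is open and contains $q$, and
the three conditions hold for $j$.

Pick $q\in W_4$. Choose a compact neighborhood $U$ of $N$ such that the sets
$U_i:=g_iU$ are pairwise disjoint, do not contain $q$, and satisfy
$U_l\subseteq g_iO_i$ for $i\neq l$. By
Proposition~\ref{prop:two-sided}~\eqref{prop:two-sided:open} there is $n$ with
$a_nO_+\subseteq U$ and $a_n^{-1}O_-\subseteq U$. Define
\[
 f_1:=g_1a_ng_2^{-1}\qquad\text{and}\qquad f_2:=g_3a_ng_4^{-1}.
\]
Then
\[
 \begin{aligned}
 f_1(g_2O_2)&\subseteq U_1,\qquad & f_1^{-1}(g_1O_1)&\subseteq U_2,\\
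 f_2(g_4O_4)&\subseteq U_3,\qquad & f_2^{-1}(g_3O_3)&\subseteq U_4.
 \end{aligned}
\]
Each $g_iO_i$ contains $q$ and the three sets $U_l$ with $l\neq i$. By
induction on the length, every non-empty reduced word in $f_1^{\pm1}$ and
$f_2^{\pm1}$ therefore maps $q$ into $U_1\cup\dots\cup U_4$. This union is
closed and does not contain $q$. So $f_1$ and $f_2$ freely generate a free
group, which embeds as a discrete subgroup of $\Isom(X)$.
\end{proof}


\section{Proper actions}
\label{sec:proper}

\begin{summary*}
For a proper action, a fixed point in $\dd F$ forces every finitely generated
subgroup to centralize a translation of $F$. This allows an induction on
$\dim F$, which proves Corollary~\ref{cor:proper}. We then give two
applications to $\CAT(0)$-groups.
\end{summary*}

An action on $X$ is \emph{proper} if for each compact $L\subseteq X$ only
finitely many group elements $g$ satisfy $gL\cap L\neq\emptyset$.

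\subsection{Groups containing a periodic Morse flat}

\begin{proof}[Proof of Corollary~\ref{cor:proper}]
Let $F$ be the Morse flat and $k:=\dim F$. The group $A$ acts properly and
cocompactly on $F$. By Bieberbach's theorem we may pass to a subgroup of finite
index and assume that $A\cong\IZ^k$ acts on $F$ by translations. Suppose that
$G$ contains no non-abelian free group.

We show by induction on $k$ that $G$ preserves $S=\dd F$. It suffices to do
this for the finitely generated subgroups of $G$ that contain $A$. So we assume
that $G$ is finitely generated. If $G$ preserves a flat parallel to $F$, we are
done. Otherwise, by the Main Theorem, $G$ fixes a point $s\in S$.

Let $(a_n)$ pull from $s$. For each generator $g$ of $G$ the distances
$d(g(ns),ns)$ are bounded, because $g$ fixes $s$. By properness the elements
$a_nga_n^{-1}$ lie in a finite set. Since there are infinitely many distinct
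$a_n$, some $a=a_n^{-1}a_{n'}\neq1$ commutes with all generators.

The set $\Min(a)$ of points of minimal displacement splits as $\IR\x X'$. The
group $G$ preserves this set and its splitting and acts on the first factor by
translations, see~\cite[II.6.8]{BH}. Moreover, $F=\IR\x F'$ for a flat
$F'\subseteq X'$. If $k=1$, we conclude that $G$ preserves $S$. Let $k>1$. The
flat $F'$ is Morse in $X'$, and $A/\langle a\rangle$ acts cocompactly on it.
The action of $G/\langle a\rangle$ on $X'$ is proper, because
$\langle a\rangle$ acts trivially on $X'$ and cocompactly on $\IR$. The group
$G/\langle a\rangle$ contains no non-abelian free group, since such a subgroup
would lift to $G$. By induction it preserves $\dd F'$. Hence $G$ preserves $S$.

It follows that $G$ preserves $P(F)=F\x C$, where $C$ is compact. The action of
$G$ on $P(F)$ is proper, and that of $A$ is cocompact. So $A$ has finite index
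in $G$.
\end{proof}

\subsection{Applications to $\CAT(0)$-groups}

Let $G$ act properly and cocompactly by isometries on $X$. Then the dimensions
of flats in $X$ are bounded. All elements of $G$ are
semi-simple~\cite[II.6.10]{BH}. By the Flat Torus Theorem~\cite[II.7.1]{BH},
every subgroup isomorphic to $\IZ^k$ acts cocompactly by translations on some
$k$-dimensional flat.

\begin{proof}[Proof of Corollary~\ref{cor:closing}]
If $r=0$, then $X$ contains no line. It is therefore bounded, and $G$ is
finite. Let $r\ge1$, and let $F$ be a flat on which the given subgroup $\IZ^r$
acts cocompactly. If $F$ bounded a flat half-space, then $X$ would contain
Euclidean $(r+1)$-balls of every radius. By cocompactness and the
Arzel\`a-Ascoli theorem it would contain a flat of dimension $r+1$. So $F$ is
Morse, and Corollary~\ref{cor:proper} applies to every subgroup of $G$ that
contains this $\IZ^r$.
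\end{proof}

\begin{corollary}\label{cor:anti-torus}
Let $G$ act properly and cocompactly by isometries on a proper
$\CAT(0)$-space $X$. Let $A\subseteq G$ be free abelian of maximal rank, and
let $F$ be a flat on which $A$ acts cocompactly. Suppose that every element of
$A$ has a positive power whose displacement function is bounded on $P(F)$.
Then $G$ is virtually abelian or contains a non-abelian free group.
\end{corollary}

\begin{proof}
We use Swenson's theorem that an infinite group acting properly and cocompactly
on a $\CAT(0)$-space has an element of infinite
order~\cite[Theorem~11]{Swenson}. In particular $G$ is finite if $A$ is
trivial, so assume that $A$ has rank $k\ge1$. After passing to a subgroup of
finite index, there are a basis $a_1,\dots,a_k$ of $A$ and $R>0$ such that
\[
 P(F)\subseteq X_R:=\{x\in X\mid d(a_ix,x)\le R\text{ for all }i\}.
\]
The centralizer $Z$ of $A$ acts cocompactly on $X_R$. Indeed, let $L$ be a
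compact set with $GL=X$. If $x\in X_R$ and $gx\in L$, then the tuple
$(ga_ig^{-1})_i$ lies in a fixed finite set. This tuple determines the coset
$gZ$. So $X_R$ is covered by the $Z$-translates of finitely many translates of
$L$.

By~\cite[II.7.1]{BH} the closed set $\Min(A)=\bigcap_i\Min(a_i)\subseteq X_R$
splits $Z$-invariantly as $\IR^k\x X'$, and $Z/A$ acts properly and
cocompactly on $X'$. An element of infinite order in $Z/A$ would produce a
subgroup $\IZ^{k+1}$ of $G$. So $Z/A$ is finite. Hence $A$ acts cocompactly on
$X_R$, and $P(F)$ lies in a bounded neighborhood of $F$. Thus $F$ is Morse, and
Corollary~\ref{cor:proper} applies.
\end{proof}


\begin{thebibliography}{99}

\bibitem{AB}
S.~Adams and W.~Ballmann, \emph{Amenable isometry groups of Hadamard spaces},
Math. Ann. \textbf{312} (1998), 183--195.

\bibitem{Auslander}
J.~Auslander, \emph{Minimal flows and their extensions}, North-Holland Math.
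Stud. 153, North-Holland, 1988.

\bibitem{Ballmann}
W.~Ballmann, \emph{Lectures on spaces of nonpositive curvature}, DMV Seminar
25, Birkh\"auser, 1995.

\bibitem{BB}
W.~Ballmann and M.~Brin, \emph{Orbihedra of nonpositive curvature}, Publ. Math.
IH\'ES \textbf{82} (1995), 169--209.

\bibitem{BL}
A.~Bartels and W.~L\"uck, \emph{Geodesic flow for $\CAT(0)$-groups}, Geom.
Topol. \textbf{16} (2012), 1345--1391.

\bibitem{BH}
M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature},
Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem{CS}
P.-E. Caprace and M.~Sageev, \emph{Rank rigidity for $\CAT(0)$ cube complexes},
Geom. Funct. Anal. \textbf{21} (2011), 851--891.

\bibitem{Gromov}
M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc.
Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{GS}
D.~Guralnik and E.~L. Swenson, \emph{A `transversal' for minimal invariant sets
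in the boundary of a $\CAT(0)$ group}, Trans. Amer. Math. Soc. \textbf{365}
(2013), 3069--3095.

\bibitem{Hamenstaedt}
U.~Hamenst\"adt, \emph{Rank-one isometries of proper $\CAT(0)$-spaces},
Contemp. Math. \textbf{501} (2009), 43--59.

\bibitem{HKS}
J.~Huang, B.~Kleiner and S.~Stadler, \emph{Morse quasiflats I}, J. Reine Angew.
Math. \textbf{784} (2022), 53--129.

\bibitem{OP}
D.~Osajda and P.~Przytycki, \emph{Tits alternative for $2$-dimensional
$\CAT(0)$ complexes}, Forum Math. Pi \textbf{10} (2022), e25.

\bibitem{PS}
P.~Papasoglu and E.~Swenson, \emph{Boundaries and JSJ decompositions of
$\CAT(0)$-groups}, Geom. Funct. Anal. \textbf{19} (2009), 558--590.

\bibitem{SW}
M.~Sageev and D.~T. Wise, \emph{The Tits alternative for $\CAT(0)$ cubical
complexes}, Bull. London Math. Soc. \textbf{37} (2005), 706--710.

\bibitem{St1}
S.~Stadler, \emph{$\CAT(0)$ spaces of higher rank}, arXiv:2202.02302.

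\bibitem{St2}
S.~Stadler, \emph{$\CAT(0)$ spaces of higher rank II}, arXiv:2212.07092.

\bibitem{St3}
S.~Stadler, \emph{Rank rigidity for $\CAT(0)$ spaces without $3$-flats},
arXiv:2212.07100.

\bibitem{Swenson}
E.~L. Swenson, \emph{A cut point theorem for $\CAT(0)$ groups}, J. Differential
Geom. \textbf{53} (1999), 327--358.

\bibitem{Tits}
J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972),
250--270.

\bibitem{Wise}
D.~T. Wise, \emph{Complete square complexes}, Comment. Math. Helv. \textbf{82}
(2007), 683--724.

\end{thebibliography}

\end{document}
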